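# Chaos and ergodicity for volume-preserving holomorphic automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arosio and Lárusson proved that a generic volume-preserving automorphism of a Stein manifold with the volume density property is chaotic. We strengthen this topological theorem to statements about volume. For a generic automorphism, almost every orbit is bounded or dense, and volume is ergodic on the set of unbounded orbits. Every ergodic transformation of a nonatomic probability space is realised, on an invariant set of locally positive volume, by a dense set of chaotic automorphisms. Finally, ℂⁿ for n ≥ 2, and every connected linear algebraic group of dimension at least 2, has a holomorphic automorphism that is ergodic for the full volume.

## 1. Results

Throughout, $X$ is a connected Stein manifold of dimension $n\ge2$ with the volume density property for a holomorphic volume form $\omega$, not assumed exact. The group $\mathrm{Aut}_\omega(X)$ of holomorphic automorphisms preserving $\omega$ is Polish in the compact-open topology. Let $\mu$ be the measure that equals Lebesgue measure in *volume charts*, that is, charts where $\omega=dz_1\wedge\dots\wedge dz_n$.

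Fix a complete Riemannian distance $d$ and put $d_L(f,g)=\sup_L d(f,g)$. "Bounded" means relatively compact, and "$\mathcal O$-convex" means compact and $\mathcal O(X)$-convex. Put
$$K(f,L)=\bigcap_{j\in\mathbb Z}f^j(L),\qquad K_f=\bigcup_{L\text{ compact}}K(f,L).$$
Thus $K_f$ is the set of points with bounded orbit. An automorphism is *chaotic* if it has a dense forward orbit and dense periodic points.

### Previous results

Chaos is generic in $\mathrm{Aut}_\omega(X)$. This is due to Fornæss and Sibony [FS97] for $\mathbb C^n$, and to Arosio and Lárusson [AL19] for exact $\omega$. After [AL20], Arosio and Lárusson removed all cohomological hypotheses in [AL25], which is the strongest result I know. There they also proved that a generic automorphism is Kupka–Smale, has dense transverse homoclinic points, and has infinite topological entropy.

These results leave open whether the dense orbits can have positive volume. The closest measure-theoretic result I know is [FS99, Corollary 3.4]: almost every point is recurrent for a generic holomorphic symplectomorphism of $\mathbb C^{2k}$. I know of no earlier example of a holomorphic automorphism of $\mathbb C^n$ that is ergodic for Lebesgue measure.

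### New results

**Theorem A.** *A generic $f\in\mathrm{Aut}_\omega(X)$, besides being chaotic, has the following properties.*

1. *Almost every point of $X\setminus K_f$ has a dense forward orbit.*
2. *Every invariant Borel subset of $X\setminus K_f$ is null or conull in $X\setminus K_f$.*

With Poincaré recurrence on each $K(f,L)$, this shows that almost every point of $X$ is recurrent. So Theorem A strengthens both the generic chaos theorem and, on $\mathbb C^2$, the recurrence theorem of [FS99].

**Theorem B.** *Let $T$ be an ergodic invertible measure-preserving transformation of a nonzero, nonatomic, standard $\sigma$-finite measure space $(Y,\nu)$. Let $f_0\in\mathrm{Aut}_\omega(X)$, let $L$ be $\mathcal O$-convex, and let $\varepsilon>0$. Assume that either*

*(a) $\nu(Y)<\mu(X\setminus(L\cup f_0L))$, or*

*(b) $\nu(Y)=\mu(X)=\infty$.*

*Then there are a chaotic $f\in\mathrm{Aut}_\omega(X)$ with $d_L(f,f_0)<\varepsilon$ and an invariant Borel set $E$, meeting every nonempty open set in positive measure, such that $(E,\mu,f)$ is isomorphic to $(Y,\nu,T)$. In case (b), moreover,*
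$$\mu(X\setminus E)<\mu(K(f_0,L))+\varepsilon .$$

A finite $\nu$ can always be rescaled to satisfy (a). Hence, on every $X$, a dense set of chaotic automorphisms have a fully supported, absolutely continuous invariant probability measure of any prescribed nonatomic ergodic type, for example Bernoulli. Their dense orbits have positive volume in every open set.

If $\mu(X)=\infty$, case (b) gives a dense set of chaotic automorphisms that are ergodic off a set of finite volume. Taking $L$ to be a point makes that volume less than $\varepsilon$. This applies to $\mathbb C^n$, linear algebraic groups, the Koras–Russell cubic, and products with $\mathbb C$ or $\mathbb C^*$.

**Theorem C.** *Let $X$ be one of the following, of dimension at least $2$:*

- *$\mathbb C^n$ with the standard form;*
- *a connected linear algebraic group with a left or right Haar form;*
- *$X'\times\mathbb C^*$ with $\omega'\wedge dz/z$, where $(X',\omega')$ is Stein with the volume density property.*

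*Then every neighbourhood of the identity in $\mathrm{Aut}_\omega(X)$ contains an $f$ that is ergodic on $(X,\mu)$, and whose Cartesian powers $f\times\dots\times f$ are all ergodic.*

The main tool is a holomorphic Lusin theorem. Let $\mathcal M$ be the group of all invertible measure-preserving transformations of $(X,\mu)$, with the weak topology recalled in §2.

**Theorem D.** *Let $L$ be $\mathcal O$-convex, $f\in\mathrm{Aut}_\omega(X)$, and $S\in\mathcal M$ with $S=f$ on $L$. There are $g_i\in\mathrm{Aut}_\omega(X)$ with $g_i\to f$ uniformly on $L$ and $g_i\to S$ weakly.*

**What is not proved.** I do not prove that ergodicity on all of $X$ is generic, or even that $X\setminus K_f$ generically has positive measure. The condition $\mu(K_f)=0$ defines a $G_\delta$ set, so Theorem A shows that ergodicity is generic if and only if this set is dense. The automorphisms of Theorem C are not claimed to have dense periodic points.

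**Sources of ideas.** Deducing ergodic properties from a Lusin theorem is Alpern's approach to the Oxtoby–Ulam theorem [AP]. Permuting cubes by Hamiltonian flows goes back to Katok [K]. Realisation by cutting and stacking on noncompact smooth manifolds appears in [AOW]. Section 6 uses the Anosov–Katok method [AK] in the Baire category form of [FH]; see [FK] for an analytic version on real spheres.

## 2. Preliminaries

We use the Oka–Weil theorem for holomorphic forms. We also use that an $\mathcal O$-convex set has a basis of $\mathcal O$-convex neighbourhoods, remains $\mathcal O$-convex when finitely many points are added, and has connected complement since $n\ge2$. We need four further results.

**(F1)** ([V1]; [F, §§4.8–4.10].) Let $v$ lie in the closure of the Lie algebra generated by a family of complete holomorphic vector fields. If the flow of $v$ exists on a compact set up to time $t$, its time-$t$ map is a uniform limit there of compositions of time maps of fields in the family.

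**(F2)** ([V2, Theorem 2], in the form used in [AL19, §5].) Let $L$ be $\mathcal O$-convex. Let $a_1\ne a_2$ and $b_1\ne b_2$ lie outside $L$. There is $h\in\mathrm{Aut}_\omega(X)$, arbitrarily close to the identity on $L$, with $h(a_j)=b_j$ and with prescribed $\omega$-preserving differentials at $a_1,a_2$. It can be chosen to have the 1-jet of the identity on a given finite subset of $L$.

**(F3)** ([AL25, Proposition 1 and Remark 1].) A generic $f\in\mathrm{Aut}_\omega(X)$ is *expelling*, meaning here that the points whose forward and backward orbits are both unbounded are dense.

**(F4)** ([T].) An automorphism is chaotic if any two nonempty open sets are visited by a common cycle.

A cycle is *transverse* if its return differential does not have eigenvalue $1$. Such cycles persist under small perturbations.

### Weak convergence

Measurable sets and maps are considered modulo null sets. An *embedding* $\pi:Y\to X$ is a measure isomorphism onto a Borel set $E(\pi)$ equipped with $\mu$. We say that $\pi_i\to\pi$ *weakly* if $\mu(\pi_iA\,\triangle\,\pi A)\to0$ whenever $\nu(A)<\infty$. By regularity of $\mu$, this is equivalent to convergence in measure on sets of finite measure. For $Y=X$, it makes $\mathcal M$ a metrisable topological group acting continuously on $L^1(\mu)$. The inclusion $\mathrm{Aut}_\omega(X)\to\mathcal M$ is continuous.

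Choose a probability measure $\nu'$ equivalent to $\nu$ and a dense sequence $(A_j)$ of sets of finite measure. Weak convergence of embeddings is induced by
$$\operatorname{dist}(\pi,\pi')=\int\min(1,d(\pi,\pi'))\,d\nu'+\sum_j2^{-j}\min\bigl(1,\mu(\pi A_j\triangle\pi'A_j)\bigr).$$
This metric is complete. Indeed, a Cauchy sequence $\pi_i$ converges in $\nu'$-measure to a map $\pi$, and $\pi_iA$ converges to a set $\Phi(A)$ whenever $\nu(A)<\infty$. Testing against $C_c(X)$ gives $\pi_*(\nu|_A)=\mu|_{\Phi(A)}$. Since $\Phi$ preserves disjointness, $\pi^{-1}\Phi(A)=A$, so $\pi$ is an embedding.

For $\mu(A)<\infty$, the function $\pi\mapsto\mu(A\cap E(\pi))$ is lower semicontinuous, because $\pi_i(\pi^{-1}A)\to A\cap E(\pi)$.

Recall that an ergodic invertible transformation of a nonatomic space is aperiodic and conservative. Almost every forward orbit therefore enters any given set of positive measure.

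### Passages

Let $S\in\mathcal M$ and $\mu(\Lambda)<\infty$. An *$(S,\Lambda)$-passage of length $m\ge0$* is a sequence $x,Sx,\dots,S^mx$ with
$$x\notin S\Lambda,\qquad S^jx\in\Lambda\quad(0\le j<m),\qquad S^mx\notin\Lambda .$$
Let $I_m(S,\Lambda)$ be the set of initial points of such passages. Passages of length $0$ are the points outside $\Lambda\cup S\Lambda$. All other passages lie in $\Lambda\cup S\Lambda$.

A forward invariant set of finite measure is invariant. Hence almost every point outside $K(S,\Lambda)$ leaves $\Lambda$ in both time directions. It follows that the sets $S^jI_m$, $0\le j\le m$, partition $X\setminus K(S,\Lambda)$. The initial points fill $X\setminus S\Lambda$, and the terminal points fill $X\setminus\Lambda$.

## 3. The approximation theorem

For use in §6 we work equivariantly. Call a finite group $\Gamma\subset\mathrm{Aut}_\omega(X)$ *admissible* if there is an invariant holomorphic function $\rho\not\equiv0$ such that:

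- $\Gamma$ acts freely on $\{\rho\ne0\}$;
- for each invariant holomorphic $(n-2)$-form $\beta$ on $X$, the field $v$ with $v\rfloor\omega=d(\rho\beta)$ lies in the closure of the Lie algebra generated by complete, invariant, divergence-free holomorphic fields.

The trivial group is admissible with $\rho=1$, by the volume density property.

Fix an admissible $\Gamma$ and an invariant $\mathcal O$-convex set $L$, possibly empty. The open set $\Omega=X\setminus(L\cup\{\rho=0\})$ is connected. Let $G\subset\mathcal M$ consist of the weak limits of sequences $h_i\in\mathrm{Aut}_\omega(X)$ that commute with $\Gamma$ and satisfy $d_L(h_i,\mathrm{id})\to0$.

The set $G$ is closed. It is also closed under composition: choose the outer approximant first, and use its uniform continuity near $L$ to choose the inner one.

A *swap* is an involution $\sigma\in\mathcal M$ commuting with $\Gamma$ for which there is a set $A$ such that the sets $\gamma A$, $\gamma\sigma A$ ($\gamma\in\Gamma$) are disjoint subsets of $\Omega$, and $\sigma$ is the identity off their union.

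**Proposition 1.** *Every swap belongs to $G$.*

*Proof.* A *box* is an open coordinate cube $Q$, relatively compact in a volume chart $V\subset\Omega$, such that the sets $\gamma V$ are disjoint and $L\cup\Gamma B$ is $\mathcal O$-convex for every closed Euclidean ball $B\subset Q$.

Every $p\in\Omega$ lies in a box. To see this, take a small chart $V$ at $p$ and an invariant $\mathcal O$-convex neighbourhood $L'\sqcup\Gamma N$ of $L\cup\Gamma p$, with $N\subset V$. Let $B\subset N$ be a closed ball. Any point of $L'\cup\Gamma N$ outside $L\cup\Gamma B$ can be separated from $L\cup\Gamma B$ by a function holomorphic near $L'\cup\Gamma N$: use a global function or a coordinate polynomial on the piece containing the point, and zero on the other pieces. By Oka–Weil, $L\cup\Gamma B$ is $\mathcal O$-convex. So any small cube about $p$ is a box.

For a box $Q$, let $G_Q$ be the closed semigroup of measure-preserving transformations of $Q$ that belong to $G$ after being extended equivariantly to $\Gamma Q$ and by the identity elsewhere. Put $\lambda=(1,\dots,1,1-n)$.

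**Step 1: rotations of balls.** Let $B\subset Q$ be a closed ball with centre $c$, and let
$$r_t(z)=c+\bigl(e^{i\lambda_jt}(z_j-c_j)\bigr)_j,\qquad t\in\mathbb R .$$
We show that the map equal to $r_t$ on $B$ and to the identity on $Q\setminus B$ lies in $G_Q$.

Put $M=L\cup\Gamma B$. Take an invariant $\mathcal O$-convex set $C\supset M$ and an invariant open set $U=U_0\sqcup\Gamma U_1$, with $L\subset U_0$ and $B\subset U_1\subset Q$. Since $M$ is $\mathcal O$-convex, there is a finite $\Gamma$-invariant family $\mathcal H\subset\mathcal O(X)$ such that $\max_{h\in\mathcal H}\operatorname{Re}h$ is negative on $M$ and positive on $C\setminus U$. For $\eta>0$ set
$$C_\eta=\{x\in C:\operatorname{Re}h(x)\notin(0,\eta)\text{ for all }h\in\mathcal H\}.$$
A closed disc minus an open strip is polynomially convex, so $C_\eta$ is $\mathcal O$-convex. Also $\mu(C\setminus C_\eta)\to0$ as $\eta\to0$.

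The set $P=\{x\in C:\max_h\operatorname{Re}h(x)\le0\}$ is open and closed in $C_\eta$, and $M\subset P\subset U$. Hence
$$P_1=P\cap\Gamma U_1\supset\Gamma B,\qquad P_0=C_\eta\setminus P_1\supset L$$
are disjoint invariant compact sets. By shrinking $U_1$ and then $\eta$, we make $\mu(C\setminus(P_0\cup\Gamma B))$ as small as we wish.

Let $v$ be the invariant holomorphic field near $C_\eta$ that generates $r_t$ near $P_1\cap U_1$ and vanishes near $P_0$. Since $\sum\lambda_j=0$, the Poincaré lemma for polynomial forms gives $v\rfloor\omega=d(\rho\beta)$, with $\beta$ invariant, holomorphic near $C_\eta$, and zero near $P_0$. Approximate $\beta$ near $C_\eta$ by global forms and average over $\Gamma$. The corresponding global fields approximate $v$ near $C_\eta$.

The real flow of $v$ preserves $P_0\cup\Gamma B$. Admissibility and (F1) therefore give elements of $\mathrm{Aut}_\omega(X)$ that commute with $\Gamma$ and are uniformly close to the required map on $P_0\cup\Gamma B$. Letting $C$ exhaust $X$ proves the claim.

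**Step 2: $G_Q$ contains every invertible measure-preserving transformation of $Q$.** For real $\psi\in C_c^\infty(Q)$ consider the flow of
$$\dot z_j=i\lambda_j\,\partial\psi/\partial\bar z_j .$$
It is Hamiltonian for a constant real symplectic form, so it preserves volume. The functions $\psi$ whose flow lies in $G_Q$ form a vector space, by the Trotter product formula. This space is closed under $C^2$ limits in $C_c^\infty(Q)$.

If $\psi=\chi(|z-c|^2)$, the flow acts on each sphere about $c$ by a rotation $r_s$, with $s$ continuous in the radius. Each time map is thus a uniform limit of products of rotations of concentric balls, and lies in $G_Q$ by Step 1. Radial functions with varying centres span a $C^2$-dense subspace, as one sees by mollifying with a radial kernel and taking Riemann sums. So all these flows lie in $G_Q$.

Subdivide $Q$ into equal cubes. The union of two cubes with a common face is $D\times D'$, where $D$ is a rectangle in one coordinate plane $z_j$. Translate so that $D$ is centred at $0$. Choose a smooth real norm on this plane whose unit ball lies in $D$ and nearly fills it. Let $H$ be a smooth function of the norm, compactly supported in the open unit ball, and equal to $a\|z_j\|^2$ for $\delta\le\|z_j\|\le1-\delta$.

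By homogeneity, the orbits of $H$ in this annulus have a common period. Choose $a$ so that the period is $2$. By symmetry, the time-one map on the annulus is $z_j\mapsto-z_j$. Now take $\psi=H(z_j)\chi(z')$, where $\chi$ is supported inside $D'$ and equals $1$ on an open set of nearly full measure. Passing to the limit, $G_Q$ contains the half-turn of $D\times D'$, which exchanges the two cubes and fixes everything else.

Products of these maps induce every permutation of the cubes. Step 2 follows because cube permutations are weakly dense as the mesh tends to zero [H].

**Step 3: swaps.** Let $\sigma$ be a swap with associated set $A$. If $A$ is cut into countably many pieces, $\sigma$ is the weak limit of finite products of the corresponding swaps. We may thus assume that $A\subset Q_0$ and $\sigma A\subset Q_m$, where $Q_0,\dots,Q_m$ are boxes and consecutive boxes meet. Cutting further, we may assume that $\mu(A)$ is as small as we wish.

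Put $A_0=A$ and $A_{m+1}=\sigma A$. For $1\le j\le m$ choose $A_j\subset Q_{j-1}\cap Q_j$ of measure $\mu(A)$, so that all the sets $\gamma A_j$, $0\le j\le m+1$, are disjoint. Identify each $A_j$ with $A$ by a measure isomorphism, using $\sigma$ for the last. By Step 2 in $Q_j$, the swap of $A_j$ and $A_{j+1}$ lies in $G$. Adjacent transpositions generate the symmetric group, so $\sigma\in G$. ∎

**Proof of Theorem D.** Replacing $S$ by $f^{-1}S$, assume $f=\mathrm{id}$, and take $\Gamma$ trivial. Let $P_1,\dots,P_m\subset X\setminus L$ be disjoint sets of finite measure. It suffices to find a product of swaps $g$ with $gP_j=SP_j$ for all $j$. If this holds for $j<k$, compose $g$ with a swap of $gP_k\setminus SP_k$ and $SP_k\setminus gP_k$. These sets have equal measure and miss $SP_j$ for $j<k$, so the equalities then hold for $j\le k$. ∎

## 4. Proof of Theorem A

Chaos is generic by [AL25, Theorem 1]. For $S\in\mathcal M$ and real $\psi\in L^1(\mu)$, define
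$$\|\psi\|_S=\inf_{u\in L^1}\|\psi-u+u\circ S\|_1=\sup\Bigl\{\Bigl|\int\psi\varphi\,d\mu\Bigr|:\ \varphi\circ S=\varphi,\ \|\varphi\|_\infty\le1\Bigr\}.\tag{1}$$
The equality is Hahn–Banach duality. The first expression shows that $\|\psi\|_S$ is upper semicontinuous in $S$.

**Lemma 2.** *For $f\in\mathrm{Aut}_\omega(X)$ and compact $L$, there is $S\in\mathcal M$ that equals $f$ on $L$ and is ergodic on $X\setminus K(f,L)$.*

*Proof.* Let $e:X\setminus fL\to X\setminus L$ send the initial point of each $(f,L)$-passage to its terminal point. It is a measure isomorphism. Choose an ergodic invertible measure-preserving transformation $\tau$ of $X\setminus fL$, and put $S=\tau e^{-1}$ on $X\setminus L$. An $S$-invariant subset of $X\setminus K(f,L)$ is a union of passages whose initial points form a $\tau$-invariant set. ∎

Fix $\psi\in L^1$, a nonempty bounded open set $U$, and $\varepsilon>0$. Let $Z_S$ be the set of points whose forward $S$-orbit misses $U$. We claim that
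$$\|\psi\|_g<\Bigl|\int\psi\Bigr|+2\int_{K_g}|\psi|+2\varepsilon,\qquad\int_{Z_g}|\psi|<\int_{K_g}|\psi|+\varepsilon\tag{2}$$
for all $g$ in a dense open subset of $\mathrm{Aut}_\omega(X)$.

Take a basic open set $\mathcal W=\{g:d_L(g,f_0)<\delta\}$ with $L$ $\mathcal O$-convex. The functions
$$m(g)=\int_{K(g,L)}|\psi|\qquad\text{and}\qquad g\mapsto\int_{Z_g}|\psi|$$
are upper semicontinuous on $\mathcal M$, being decreasing limits of continuous functions. Put $m_0=\inf_{\mathcal W}m$. By (F3), there is an expelling $f\in\mathcal W$ with $m(f)<m_0+\varepsilon$. Then $U\setminus K(f,L)$ is nonempty and open.

For the map $S$ of Lemma 2 we have $Z_S\subset K(f,L)$. Invariant functions are constant off $K(f,L)$, so (1) gives $\|\psi\|_S\le|\int\psi|+2m(f)$. By Theorem D and upper semicontinuity, the open set of $g\in\mathcal W$ satisfying
$$\|\psi\|_g<\Bigl|\int\psi\Bigr|+2(m_0+\varepsilon),\qquad\int_{Z_g}|\psi|<m_0+\varepsilon$$
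is nonempty. For such $g$ we have $m_0\le m(g)\le\int_{K_g}|\psi|$. This proves the claim.

Let $\psi$ range over a countable dense subset of $L^1$, $U$ over a countable basis, and $\varepsilon$ over the numbers $1/k$. For generic $g$, the inequalities (2) then hold with $\varepsilon=0$ and $\le$ in place of $<$. By continuity they hold for all $\psi\in L^1$.

Apply them to functions $\psi$ vanishing on $K_g$. The second shows that $Z_g\setminus K_g$ is null for each $U$, which is assertion 1. The first shows that every bounded invariant function annihilates all such $\psi$ of integral zero. It is therefore constant on $X\setminus K_g$, which is assertion 2. ∎

## 5. Proof of Theorem B

We construct automorphisms and embeddings of $Y$ that intertwine the dynamics on larger and larger compact sets. We first show how to add cycles to Theorem D, using the closing argument of [FS97, AL19].

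**Lemma 3.** *In Theorem D the $g_i$ can be chosen expelling. Suppose in addition that $U,U'\subset L$ are nonempty open sets and $L\cup fL\subset\operatorname{int}C$. Then each $g_i$ can also be chosen to have a transverse cycle in $\operatorname{int}C$ that visits $U$ and $U'$.*

*Proof.* Let $\mathcal N$ be a weakly open neighbourhood of $S$ and let $\delta>0$. The set
$$\mathcal U=\{g\in\mathrm{Aut}_\omega(X)\cap\mathcal N:d_L(g,f)<\delta\}$$
is open and nonempty, so it contains an expelling $g$. This proves the first statement.

For the second, take $\delta$ so small that all members of $\mathcal U$ map $L$ into $\operatorname{int}C$. Having the required cycle is an open condition, so by (F3) it suffices to find one member of $\mathcal U$ that has it.

Choose disjoint $(g,L)$-passages $x_0,\dots,x_m$ and $y_0,\dots,y_l$ through $U$ and $U'$. Their union $c$ lies in $L\cup gL$. The points $x_m,y_l,g^{-1}x_0,g^{-1}y_0$ lie outside $L$. By (F2), there are $h_i\to\mathrm{id}$ uniformly on $L$, fixing $c\cap L$ to first order, with
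$$h_i(x_m)=g^{-1}y_0,\qquad h_i(y_l)=g^{-1}x_0 .$$
We prescribe the two differentials so that $c$ is a transverse cycle of $gh_i$.

Choose $\mathcal O$-convex neighbourhoods $M_i$ of $L\cup c$ with $\mu(M_i\setminus L)\to0$. Since $h_iL$ lies in shrinking neighbourhoods of $L$, also $\mu(h_iM_i\setminus L)\to0$. Extend $h_i|_{M_i}$ to $S_i\in\mathcal M$, equal to the identity off $M_i\cup h_iM_i$. Then $S_i\to\mathrm{id}$ weakly.

For large $i$ we have $gS_i\in\mathcal N$ and $d_L(gh_i,f)<\delta$. Theorem D, applied to $M_i$, $gh_i$ and $gS_i$, gives a member of $\mathcal U$ so close to $gh_i$ on $M_i$ that the cycle persists. ∎

### Models

Call $F\subset X$ *essentially unbounded* if it has positive measure outside every compact set. If $0<a<\mu(F)$, or if $a=\mu(F)=\infty$, such a set splits into two essentially unbounded sets, the first of measure $a$.

An embedding $\pi$ of a subset $Y'\subset Y$ is *adapted* to $(f,L)$ if its image is a union of $(f,L)$-passages, each of the form $\pi y,\pi Ty,\dots,\pi T^my$. A *model* for $(f,L)$ is an adapted embedding of all of $Y$ such that $E(\pi)$ and $X\setminus E(\pi)$ are both essentially unbounded. A model satisfies
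$$\pi Ty=f\pi y\quad\text{whenever }\pi y\in L.\tag{3}$$

Points outside $L\cup fL$ are passages of length zero. This gives the following extension rule.

**(∗)** Let $\pi:Y'\to X$ be adapted to $(f,L)$. Suppose that $F$ is essentially unbounded, misses $\pi Y'\cup L\cup fL$, and satisfies $0<\nu(Y\setminus Y')<\mu(F)$. Then $\pi$ extends to a model by mapping $Y\setminus Y'$ into $F$.

**Lemma 4.** *Let $\pi$ be a model for $(f,L)$, with image $E$. There is $S\in\mathcal M$, with $S=f$ on $L$ and $S\pi=\pi T$, that has the following property. Let $C$ be compact, let $g_i\in\mathrm{Aut}_\omega(X)$ tend weakly to $S$, and let*
$$(\Lambda_i,\Lambda)=(C,C)\quad\text{or}\quad(\Lambda_i,\Lambda)=(g_i^{-1}C,S^{-1}C).$$
*Then for large $i$ there are models $\pi_i$ for $(g_i,\Lambda_i)$ with $\pi_i\to\pi$.*

*Proof.* The map $\pi T\pi^{-1}$ agrees with $f$ on $E\cap L$. As $E$ is a union of passages, $f(E\cap L)=E\cap fL$. The two maps therefore combine to an isomorphism $E\cup L\to E\cup fL$. Extend it by any isomorphism
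$$fL\setminus(E\cup L)\to L\setminus(E\cup fL),$$
these sets having equal measure, and by the identity off $E\cup L\cup fL$. This defines $S$.

The invariant set $K(S,\Lambda)$ lies in $C$. Since $E$ is essentially unbounded and $S|_E$ is ergodic, $E\cap K(S,\Lambda)$ is null. So $E$ is a union of $(S,\Lambda)$-passages. Put
$$B_m=E\cap I_m(S,\Lambda),\qquad B_{m,i}=B_m\cap I_m(g_i,\Lambda_i).$$
For each $j\in\mathbb Z$ we have $\mu(g_i^j\Lambda_i\triangle S^j\Lambda)\to0$. Hence $\mu(B_m\setminus B_{m,i})\to0$ for every $m\ge0$. Define
$$\pi_i(T^j\pi^{-1}x)=g_i^jx\qquad(x\in B_{m,i},\ 0\le j\le m).$$
Distinct passages are disjoint, so $\pi_i$ is an adapted embedding of a set $Y_i$. Since $\sum_{m\ge1}(m+1)\mu(B_m)\le2\mu(C)$, dominated convergence gives
$$\nu(Y\setminus Y_i)=\sum_{m\ge0}(m+1)\,\mu(B_m\setminus B_{m,i})\to0 .$$
By discarding a small set of passages, we may assume that this measure is positive.

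The set $F=X\setminus(E\cup L\cup fL\cup C)$ is essentially unbounded. It is fixed pointwise by $S$, so it misses $\Lambda\cup S\Lambda$. Thus $F_i=F\setminus(\Lambda_i\cup g_i\Lambda_i)$ is essentially unbounded, misses $\pi_iY_i$, and has measure tending to $\mu(F)>0$. For large $i$, rule (∗) extends $\pi_i$ to a model.

Finally, let $A\subset T^j\pi^{-1}B_m$ have finite measure, where $0\le j\le m$. Then $\pi_iA$ differs by measure $o(1)$ from $g_i^jS^{-j}\pi A$, which tends to $\pi A$. Hence $\pi_i\to\pi$. ∎

**Lemma 5.** *Let $\pi$ be a model for $(f,L)$ with image $E$, and let $B\subset I_m(f,L)\setminus E$ be bounded and of positive measure. Arbitrarily near $\pi$ there is a model whose image contains the passages starting in some positive-measure subset of $B$. In case (b), its image can be made to contain all passages starting in $B$, as well as $E\cap C$ for a given compact $C$.*

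*Proof.* The passages starting in $B$ miss $E$. Suppose that $W,TW,\dots,T^mW$ are disjoint, with union $Z$, and let $\iota:W\to B$ be an embedding. Then
$$T^jw\mapsto f^j\iota(w)\tag{4}$$
is an adapted embedding of $Z$.

*Case (b).* Let $A\supset\pi^{-1}(L\cup fL\cup C)$ be any set of finite measure. Choose a subset $W'$ of $Y\setminus\bigcup_{j=0}^mT^{-j}A$, maximal modulo null sets, such that $W',\dots,T^mW'$ are disjoint. By aperiodicity and maximality, $\bigcup_{|j|\le m}T^jW'$ covers $Y\setminus\bigcup_{j=0}^mT^{-j}A$. So $\nu(W')=\infty$.

Take $W\subset W'$ of measure $\mu(B)$, and redefine $\pi$ on $Z$ by (4). Only passages of length zero have been removed. The new image has infinite measure, and its complement contains $X\setminus E$ minus a bounded set. So we have a model. It agrees with $\pi$ on $A$, and is therefore as close to $\pi$ as we wish when $A$ is large.

*Case (a).* By aperiodicity we may take $\nu(W)$ positive and arbitrarily small. Choose a union $Z'\supset Z$ of $\pi$-preimages of passages with $\nu(Z'\setminus Z)>0$. Since passages are finite and $\nu(Y)<\infty$, we can make $\nu(Z')$ arbitrarily small. Keep $\pi$ on $Y\setminus Z'$, use (4) on $Z$, and apply (∗) with $F=X\setminus(E\cup L\cup fL\cup B)$. ∎

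### The induction

Let $(C_k)$ be a compact exhaustion of $X$. Let $(U_k,U_k')$ run through the pairs in a countable basis of nonempty bounded open sets, each pair occurring for infinitely many even $k$. In case (b), fix $c$ with
$$\mu(K(f_0,L))<c<\mu(K(f_0,L))+\varepsilon .$$

Put $L_0=L$. Either hypothesis of the theorem provides a model $\pi_0$ for $(f_0,L_0)$ with image outside $L\cup f_0L$. We construct expelling automorphisms $f_{k+1}$, $\mathcal O$-convex sets $L_{k+1}\supset L_k$, and models $\pi_{k+1}$ for $(f_{k+1},L_{k+1})$, with images $E_{k+1}$. Given any $\delta_k>0$, we arrange that:

1. $d_{L_k}(f_{k+1},f_k)<\delta_k$ and $\operatorname{dist}(\pi_{k+1},\pi_k)<\delta_k$.
2. $C_k\subset\operatorname{int}L_{k+1}$ for even $k$, and $C_k\subset f_{k+1}(\operatorname{int}L_{k+1})$ for odd $k$.
3. If $k$ is even and $U_k\cup U_k'\subset L_k$, then $f_{k+1}$ has a transverse cycle in $\operatorname{int}L_{k+1}$ visiting $U_k$ and $U_k'$.
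4. $\mu(E_{k+1}\cap U_k)>0$ for $k\ge1$.
5. In case (b), $\mu(C_k\setminus E_{k+1})<c$ and $\mu(K(f_{k+1},L_{k+1}))<c$.

Choose an $\mathcal O$-convex $C$ whose interior contains $C_k\cup U_k\cup L_k\cup f_kL_k$. We first replace $\pi_k$ by a model $\pi'$ for $(f_k,L_k)$ within distance $\delta_k/2$, with image $E'$.

For $k\ge1$, the open set $U_k\setminus K(f_k,L_k)$ is nonempty and is covered, modulo null sets, by passages. Lemma 5 lets us arrange $\mu(E'\cap U_k)>0$. In case (b) we know that $\mu(K(f_k,L_k))<c$. Applying Lemma 5 to the unused parts of $I_m(f_k,L_k)\cap C$, for sufficiently many $m$, we also arrange $\mu(C\setminus E')<c$.

Apply Lemma 4 to $\pi'$ to obtain $S$. Lemma 3 gives expelling $g_i$ that tend to $S$ weakly and to $f_k$ uniformly on $L_k$, with a cycle as in property 3 when one is required. Take $\Lambda_i=C$ for even $k$ and $\Lambda_i=g_i^{-1}C$ for odd $k$. These sets are $\mathcal O$-convex and contain $L_k$ for large $i$. Lemma 4 gives models $\pi_i'\to\pi'$ for $(g_i,\Lambda_i)$. For large $i$, set
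$$(f_{k+1},L_{k+1},\pi_{k+1})=(g_i,\Lambda_i,\pi_i').$$

Properties 1–3 hold by construction. Property 4 and the first part of property 5 follow from lower semicontinuity. For the second part, note that $K(g_i,\Lambda_i)\subset\Lambda_i\setminus E(\pi_i')$. Since $E'$ is $S$-invariant,
$$\limsup_i\mu(\Lambda_i\setminus E(\pi_i'))\le\mu(\Lambda\setminus E')=\mu(C\setminus E')<c .$$
This completes the inductive step.

### The limit

The inclusion $C_k\subset f_{k+1}(\operatorname{int}L_{k+1})$ for odd $k$, and the cycle in property 3, persist under holomorphic perturbations that are small on $L_{k+1}$. Property 4 and the first inequality of property 5 persist under small perturbations of the embedding. Choose the $\delta_k$ successively so that $\sum\delta_k<\varepsilon$ and each tail $\sum_{j>k}\delta_j$ is within the tolerances from step $k$.

Then $f_k$ converges locally uniformly to a holomorphic map $f$, and $\pi_k$ converges to an embedding $\pi$, with image $E$. Since $f^*\omega=\omega$, the map $f$ is a locally biholomorphic limit of injective maps, hence injective. It is surjective by property 2 for odd $k$. Thus $f\in\mathrm{Aut}_\omega(X)$ and $d_L(f,f_0)<\varepsilon$. It is chaotic by property 3 and (F4).

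Along a subsequence, $\pi_k\to\pi$ almost everywhere. The interiors of the $L_k$ exhaust $X$, so (3) gives $f\pi=\pi T$. Property 4 shows that $E$ meets every nonempty open set in positive measure. In case (b), property 5 gives $\mu(X\setminus E)\le c$. ∎

## 6. Proof of Theorem C

We use two theorems of Kaliman and Kutzschebauch. A product of Stein manifolds with the volume density property has that property [KK11, §4]. So does an affine homogeneous space of a linear algebraic group with an invariant algebraic volume form [KK17, Theorem 1.3]. Every manifold in Theorem C has infinite volume.

**Lemma 6.** *Each manifold in Theorem C has a continuous action $\theta\mapsto R_\theta\in\mathrm{Aut}_\omega(X)$ of $\mathbb T=\mathbb R/\mathbb Z$, free off a null set, such that $\Gamma_q=\langle R_{1/q}\rangle$ is admissible for every prime $q>n$.*

*Proof.* On $\mathbb C^n$ put $R_\theta z=(e^{2\pi i\lambda_j\theta}z_j)_j$, with $\lambda=(1,\dots,1,1-n)$, and take $\rho=(z_1\cdots z_n)^q$. Each $\lambda_j$ is a unit modulo $q$. Expanding $\rho\beta$ in a Taylor series, we need only treat the fields
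$$v=\partial_i(z^\alpha)\,\partial_j-\partial_j(z^\alpha)\,\partial_i\qquad(i\ne j),$$
where all $\alpha_k\ge q$ and $\langle\lambda,\alpha\rangle\equiv\lambda_i+\lambda_j\pmod q$.

If $n\ge3$, choose $k\ne i,j$ and $0\le s<q$ so that $a=z_j^{\alpha_j}z_k^s$ has weight $\lambda_i$ modulo $q$. Then $b=z^\alpha/a$ is a monomial of weight $\lambda_j$ modulo $q$, independent of $z_j$. The fields $a\partial_i$ and $b\partial_j$ are complete, invariant and divergence-free, and $[a\partial_i,b\partial_j]=v$.

If $n=2$, then $\pm v$ is the Hamiltonian field of $z_1^az_2^b$, with $a\equiv b\pmod q$. It is complete if $a=b$. If $a>b$, use the Poisson bracket
$$\{z_1^{a-b},(z_1z_2)^{b+1}\}=(a-b)(b+1)z_1^az_2^b .$$
Both functions on the left have complete invariant Hamiltonian fields. The case $a<b$ is symmetric.

For the other manifolds, note that a freely acting $\Gamma_q$ is admissible, with $\rho=1$, whenever $X/\Gamma_q$ has the volume density property. Indeed, invariant fields descend and complete fields lift. On $X'\times\mathbb C^*$, rotate the second factor. The quotient is again $X'\times\mathbb C^*$, with a constant multiple of the product form.

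For a linear algebraic group, inversion reduces us to a left Haar form. Take a Levi decomposition with reductive part $H$. The map $(h,u)\mapsto h\exp u$, with $u$ in the Lie algebra of the unipotent radical, identifies $H\times\mathbb C^m$ and its product Haar form with $(X,\omega)$. If $H$ is trivial, this is $\mathbb C^n$. Otherwise $H$ contains $\mathbb C^*$, whose unit circle acts freely by right translations. The Haar form on the direct product is bi-invariant, so [KK17] applies to $(H\times\mathbb C^m)/\Gamma_q$. ∎

Let $\mathcal A$ be the closure in $\mathrm{Aut}_\omega(X)$ of the set of all conjugates $hR_\theta h^{-1}$, with $h\in\mathrm{Aut}_\omega(X)$. It is a Baire space containing the identity. Fix $r\ge1$, a function $\Psi\in L^1(X^r)$ of integral zero, and $\varepsilon>0$. Using (1) on $X^r$, we show that the relatively open set
$$\{f\in\mathcal A:\|\Psi\|_{f^{\times r}}<\varepsilon\}\tag{5}$$
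is dense in $\mathcal A$. By separability and (1), all Cartesian powers of a generic $f\in\mathcal A$ are then ergodic, which proves the theorem.

It suffices to approximate $hR_{p/q}h^{-1}$, for primes $q>n$, by members of (5). Replacing $\Psi$ by $\Psi\circ h^{\times r}$, we may assume $h=\mathrm{id}$. Let $P$ denote averaging over the diagonal circle action on $X^r$. Suppose that $u\in\mathrm{Aut}_\omega(X)$ commutes with $\Gamma_q$ and
$$\|P(\Psi\circ u^{\times r})\|_1<\varepsilon.\tag{6}$$
For irrational $\alpha$, bounded $R_\alpha^{\times r}$-invariant functions are invariant under the whole diagonal action. So $uR_\alpha u^{-1}$ belongs to (5), by (1). These maps tend to $R_{p/q}$ as $\alpha\to p/q$. By Proposition 1 with $L=\varnothing$, it now suffices to find a swap $\sigma$ for $\Gamma_q$ that satisfies (6) in place of $u$.

A Borel cross-section identifies $(X,\mu)$ with $(W,\kappa)\times\mathbb T$, where $\kappa$ is infinite, $\sigma$-finite and nonatomic. By $L^1$ approximation, we may assume that $\Psi$ is a linear combination of indicator functions of products of sets $A_{j,k}=R_{k/q}A_j$. Here $(A_j)$ is a finite partition of $W_0\times[0,1/q)$, with $0<\kappa(W_0)<\infty$, and $k\in\mathbb Z/q$.

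Choose $W_1$ disjoint from $W_0$ and of the same measure. Partition $[0,1/q)$ into intervals $J_j$ of lengths $\mu(A_j)/\kappa(W_0)$. For a measurable function $N:W_1\to\mathbb N$ with $N\equiv1\pmod q$, put
$$Z_{j,k}=\{(w,\theta)\in W_1\times\mathbb T:N(w)\theta\in J_j+k/q\}.$$
These sets partition $W_1\times\mathbb T$. They satisfy $R_{1/q}Z_{j,k}=Z_{j,k+1}$ and $\mu(Z_{j,k})=\mu(A_{j,k})$. Hence there is a swap $\sigma$ with $\sigma Z_{j,k}=A_{j,k}$. The function $\Psi\circ\sigma^{\times r}$ vanishes off $(W_1\times\mathbb T)^r$, and there it equals
$$\Phi(N(w_1)\theta_1,\dots,N(w_r)\theta_r),$$
where $\Phi$ is a step function on $\mathbb T^r$ of mean zero that does not depend on $N$.

Choose a trigonometric polynomial $\Phi_0$ of mean zero with $\kappa(W_1)^r\|\Phi-\Phi_0\|_1<\varepsilon/2$. Choose an integer $b>1$, with $b\equiv1\pmod q$, exceeding the absolute values of all coordinates of its frequencies. Split $W_1$ into $m$ parts of equal measure, and put $N=b^l$ on the $l$-th part.

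If $w_1,\dots,w_r$ lie in distinct parts, then $\sum_i k_iN(w_i)\ne0$ for every frequency $(k_1,\dots,k_r)$ of $\Phi_0$. For these tuples, the diagonal average of $\Phi_0(N(w_1)\theta_1,\dots,N(w_r)\theta_r)$ vanishes. The other tuples form a proportion at most $r^2/m$ of $W_1^r$. Therefore
$$\|P(\Psi\circ\sigma^{\times r})\|_1<\frac\varepsilon2+\frac{r^2}{m}\,\kappa(W_1)^r\,\|\Phi_0\|_\infty ,$$
which is less than $\varepsilon$ for large $m$. ∎

## References

- [AK] D. V. Anosov, A. B. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970).
- [AL19] L. Arosio, F. Lárusson, *Chaotic holomorphic automorphisms of Stein manifolds with the volume density property*, arXiv:1805.02086.
- [AL20] L. Arosio, F. Lárusson, *Generic aspects of holomorphic dynamics on highly flexible complex manifolds*, arXiv:1910.01418.
- [AL25] L. Arosio, F. Lárusson, *Generic conservative dynamics on Stein manifolds with the volume density property*, arXiv:2507.23133.
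- [AOW] P. Arnoux, D. Ornstein, B. Weiss, *Cutting and stacking, interval exchanges and geometric models*, Israel J. Math. 50 (1985).
- [AP] S. Alpern, V. S. Prasad, *Typical Dynamics of Volume Preserving Homeomorphisms*, Cambridge University Press, 2000.
- [F] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.
- [FH] A. Fathi, M. Herman, *Existence de difféomorphismes minimaux*, Astérisque 49 (1977).
- [FK] B. Fayad, A. Katok, *Analytic uniquely ergodic volume preserving maps on odd spheres*, arXiv:1309.3137.
- [FS97] J. E. Fornæss, N. Sibony, *The closing lemma for holomorphic maps*, Ergodic Theory Dynam. Systems 17 (1997).
- [FS99] J. E. Fornæss, N. Sibony, *Complex dynamics in higher dimension*, in Several Complex Variables, MSRI Publ. 37 (1999).
- [H] P. R. Halmos, *Lectures on Ergodic Theory*, 1956.
- [K] A. B. Katok, *Ergodic perturbations of degenerate integrable Hamiltonian systems*, Math. USSR Izv. 7 (1973).
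- [KK11] S. Kaliman, F. Kutzschebauch, *On the present state of the Andersén–Lempert theory*, CRM Proc. Lecture Notes 54 (2011).
- [KK17] S. Kaliman, F. Kutzschebauch, *Algebraic (volume) density property for affine homogeneous spaces*, Math. Ann. 367 (2017).
- [T] P. Touhey, *Yet another definition of chaos*, Amer. Math. Monthly 104 (1997).
- [V1] D. Varolin, *The density property for complex manifolds and geometric structures*, J. Geom. Anal. 11 (2001).
- [V2] D. Varolin, *The density property for complex manifolds and geometric structures II*, Internat. J. Math. 11 (2000).
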